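\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\renewcommand\P{\mathbf P}
\newcommand\E{\mathbf E}
\newcommand\bN{\mathbf N}
\newcommand\cE{\mathcal E}
\newcommand\eps{\varepsilon}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Universality of rare events for zeroes of random polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f=\sum_{k=0}^n c_k\xi_kz^k$ be a flat, elliptic or Kac polynomial with iid coefficients $\xi_k$, and let $\tilde f$ be its gaussian counterpart. The local universality theorem of Tao and Vu compares their zeroes with an additive error $n^{-c}$, so it says nothing about rare events. We prove universality with a \emph{relative} error. If the $\xi_k$ have stretched exponential tails (random signs, for instance), then every event $A$ determined by the zeroes in $n^c$ microscopic windows, observed at resolution $e^{-n^c}$, obeys
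$$\P_f(A)=(1+O(n^{-c}))\,\P_{\tilde f}(A)+O(e^{-n^c}).$$
The windows must avoid the origin and, for Kac polynomials, the roots of unity of low order. The lower bound needs only $2+\eps$ moments. It follows that the hole probability, the Jancovici--Lebowitz--Manificat law and the forbidden region around a hole are universal.

We also find where universality ends. For flat polynomials with random signs, a large disk of radius $r$ in the bulk is free of zeroes with probability $\exp(-(e^2/4+o(1))r^4)$ when $r=o(n^{1/6}/\log n)$, but with probability $\exp(-\Theta(r\sqrt n))$ when $r\ge n^{1/6}$.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Models of random polynomials}

This paper asks how much of the behaviour of the zeroes of a gaussian polynomial survives when its coefficients are replaced by other random variables, possibly discrete ones. Fix $0<\eps<1/4$.

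\begin{definition}[Random polynomials]
An \emph{atom distribution} is a random variable $\xi$ with $\E\xi=0$, $\E|\xi|^2=1$ and $\E|\xi|^{2+\eps}<\infty$, which is either real (the \emph{real case}) or complex with $\E\xi^2=0$ (the \emph{complex case}). Given $c_0,\dots,c_n>0$ and independent copies $\xi_k$ of $\xi$, put
$$f(z):=\sum_{k=0}^nc_k\xi_kz^k .$$
We write $\tilde f$ for the same polynomial with standard real, respectively complex, gaussian coefficients.
\end{definition}

The classical examples are
\begin{itemize}
\item[(i)] \emph{flat} (Weyl) polynomials, with $c_k^2=1/k!$;
\item[(ii)] rescaled \emph{elliptic} polynomials, with $c_k^2=\binom nkn^{-k}$;
\item[(iii)] \emph{Kac} polynomials, with $c_k=1$.
\end{itemize}
The number of zeroes of a function $h$ in a set $\Omega$, with multiplicity, is denoted $N_\Omega(h)$.

\subsection{Rare events in the gaussian case}

The local model for flat polynomials is the gaussian entire function $G(z)=\sum_{j\ge0}g_jz^j/\sqrt{j!}$, where the $g_j$ are independent standard complex gaussians. Several of the main theorems about its zeroes concern very unlikely events. Sodin and Tsirelson \cite{ST} found the order of the logarithm of the hole probability, and Nishry \cite{Ni} (see also \cite{GN}) found the constant: as $r\to\infty$,
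\begin{equation}\label{hole}
\P(N_{B(0,r)}(G)=0)=\exp\big(-(e^2/4+o(1))r^4\big).
\end{equation}
Nazarov, Sodin and Volberg \cite{NSV} proved the Jancovici--Lebowitz--Manificat law: for fixed $\alpha>1/2$,
\begin{equation}\label{jlm}
\P(|N_{B(0,r)}(G)-r^2|>r^\alpha)=\exp(-r^{\varphi(\alpha)+o(1)}),
\end{equation}
where $\varphi(\alpha)$ equals $2\alpha-1$ for $\alpha\le1$, $3\alpha-2$ for $1\le\alpha\le2$, and $2\alpha$ for $\alpha\ge2$. Ghosh and Nishry \cite{GN} discovered that a hole is surrounded by a forbidden region: for fixed small $\tau>0$,
\begin{equation}\label{forb}
\P\big(N_{\{(1+\tau)r<|z|<(1-\tau)\sqrt e\,r\}}(G)>\tau r^2\ \big|\ N_{B(0,r)}(G)=0\big)\to0 .
\end{equation}

\subsection{Universality}

Tao and Vu \cite{TV} proved that the local correlation functions of $f$ and $\tilde f$, integrated against smooth test functions, differ by $O(n^{-c})$. Their method has since been extended to many other ensembles; see \cite{NV}. By \eqref{hole}, an error of this size already hides holes of radius $C(\log n)^{1/4}$.

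Finer comparisons go back to Konyagin and Schlag \cite{KS}. The papers \cite{CN,DNN,ANW} prove local limit theorems or Edgeworth expansions for boundedly many values of a random polynomial and its derivative, at scales $n^{-O(1)}$. For recent progress on root separation and on fluctuations of real zeroes see \cite{MY,AN}. A hole of radius $r$, however, forces about $r^2$ linear forms in the coefficients to be exponentially small in $r^2$. Butez and Zeitouni \cite{BZ} proved a universal large deviation principle for Kac polynomials, but their coefficients have a density. For discrete coefficients we know of no earlier analogue of \eqref{hole}--\eqref{forb} with $r$ a power of $n$. Indeed, a flat series with random signs never has a large hole centred at the origin \cite{Ni}.

Our first main result, Theorem \ref{main}, shows that all local events have the gaussian probability up to a factor $1+O(n^{-c})$, down to probabilities and length scales of size $e^{-n^c}$. It covers the three classical ensembles, real as well as complex zeroes, and $n^c$ windows at once. Our second main result, Theorem \ref{sharp}, shows for flat polynomials with random signs that the law \eqref{hole} persists up to radius $n^{1/6}$, apart from a logarithm, and that a different law holds beyond that radius.

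As in \cite{TV}, we first compare values of $f$ and $\tilde f$ and then pass to zeroes. The comparison is now between densities, in high dimension. It rests on a deterministic fact: the coefficient sequence of a linear combination of values of $f$ cannot be close to an integer sequence unless it is small. For flat and elliptic polynomials the reason is that such a sequence must die out and can only do so slowly; this refines the use of lacunary subsequences in \cite{TV}. For Kac polynomials on the unit circle the reason is arithmetic.

Several tools are borrowed. We use Cram\'er's exponential tilting, Hal\'asz's way of bounding characteristic functions, and the pigeonhole argument of Thue and Pisot that turns near-integers into a linear recurrence. Theorem \ref{sharp} uses a multiplicative form of Lindeberg's swapping argument, together with a biased choice of signs that resembles the self-balancing walk of \cite{ALS}.

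\subsection{Notation}

The degree $n$ is always large. Implied constants, and the small positive constants denoted $\sigma$, may depend on $\eps$ and on the law of $\xi$. We write $\|t\|$ for the distance from $t$ to the nearest integer, and $tB$ for the disk concentric with $B$ and $t$ times as large. We identify $\C^d$ with $\R^{2d}$. The letter $Z$ denotes a standard gaussian vector in $\R^{2d}$, independent of everything else. Put
$$V(z):=\sum_kc_k^2|z|^{2k},\qquad a_k(z):=c_k|z|^k/\sqrt{V(z)}.$$
Except in Proposition \ref{signs} and Section \ref{sec:sharp}, we set
$$c:=\eps^2/100,\qquad L:=n^c,\qquad \delta:=e^{-L^2}.$$
For two probabilities, $p\approx\tilde p$ means $p=(1+O(1/L))\tilde p+O(e^{-L})$.

\section{A replacement principle for rare events}

\begin{definition}[Regular points and cells]\label{cell}
A point $z\ne0$ is \emph{$(\kappa,\Lambda)$-regular} if
$$|\log(a_{k+1}(z)/a_k(z))|\le\kappa\quad\text{whenever}\quad\max(a_k(z),a_{k+1}(z))\ge e^{-100\Lambda}.$$
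It is \emph{regular} if this holds with $\kappa=n^{-\eps/2}$ and $\Lambda=L^2$. A \emph{cell} is a disk $B=B(z_0,\rho)$, with $|z_0|\le n$ and $n^{-2}\le\rho\le|z_0|/10$, such that every $z\in5B$ is regular and obeys
\begin{equation}\label{norm}
\sum_ka_k(z_0)|z/z_0|^{k-k_0}\le n^2 .
\end{equation}
Here $k_0$ is a fixed index maximizing $a_k(z_0)$.
\end{definition}

We normalize a function $h$ on a cell by setting $h_B(z):=V(z_0)^{-1/2}(z/|z_0|)^{-k_0}h(z)$. Thus
\begin{equation}\label{fB}
f_B(z)=\sum_k\xi_ka_k(z_0)(z/|z_0|)^{k-k_0}.
\end{equation}

Consider a family of at most $L$ cells. On the boundary of each $2B$ place $\lceil2L^2\rceil$ equally spaced points. The values of the functions $h_B$ at these points form the \emph{sample vector} $X(h)\in\C^d$, where $d\le3L^3$.

A \emph{test set} is a disk or, in the real case, a real interval, whose closure lies in the union of the cells. It may be open or closed, and arbitrarily small. Given test sets $\Omega_1,\dots,\Omega_m$, put $\bN(h):=(N_{\Omega_j}(h))_{j\le m}$.

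\begin{theorem}[Replacement principle]\label{replace}
Take at most $L$ cells and at most $e^L$ test sets. Let $h$ be a random holomorphic function on the union of the disks $5B$, real on the real axis if some test set is an interval. Let $\cE$ be an event with the following properties.
\begin{itemize}
\item[(i)] (Crude bound) On $\cE$ one has $|h_B|\le e^L$ on $4B$ for every cell $B$.
\item[(ii)] (Comparability of values) Uniformly in Borel sets $S\subset\C^d$,
$$\P(\cE,\ X(h)+\delta Z\in S)\approx\P(X(\tilde f)+\delta Z\in S).$$
\end{itemize}
Then $\P(\cE,\ \bN(h)\in A)\approx\P(\bN(\tilde f)\in A)$, uniformly over all sets $A$.
\end{theorem}

This is proved in Section \ref{sec:replace}.

\section{Guaranteeing the assumptions}

Call a set $\mathcal D$ of regular points \emph{admissible} if one of the following holds.
\begin{itemize}
\item[(a)] There is an index $k_*$ with $a_{k_*}(z)\le e^{-100L^2}$ for all $z\in\mathcal D$.
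\item[(b)] All $c_k$ equal $1$, and $\mathcal D$ is at distance at least $\frac14n^{-1+\eps}$ from the roots of unity of order at most $n^\eps$.
\end{itemize}
An admissible set remains admissible when its complex conjugate is added to it.

\begin{theorem}[Local limit theorem for values]\label{llt}
Let $z_1,\dots,z_d$, with $d\le3L^3$, lie in an admissible set. Let $|\lambda_j|\le n^2$, let $X:=(\lambda_jf(z_j)/\sqrt{V(z_j)})_{j\le d}$, and define $\tilde X$ from $\tilde f$ in the same way. There is an event $\cE\subset\{\max_k|\xi_k|\le n\}$ with
\begin{equation}\label{Ebound}
\P(\cE^c)\ll\min\big(n^{-c},\ n\P(|\xi|>n^c)\big)
\end{equation}
such that $\P(\cE,\ X+\delta Z\in S)\approx\P(\tilde X+\delta Z\in S)$ uniformly in Borel sets $S$.
\end{theorem}

The points need not be separated. The proof, in Section \ref{sec:llt}, uses two facts about sequences of the form
\begin{equation}\label{expsum}
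x_k=\sum_{\nu=1}^{d}\beta_\nu\frac{c_kz_\nu^k}{\sqrt{V(z_\nu)}}\quad(0\le k\le n),\qquad\sum_\nu|\beta_\nu|\le e^{3\Lambda}.
\end{equation}
Both are proved in Section \ref{sec:exp}.

\begin{lemma}[Slow decay]\label{slow}
Let $\Lambda\ge\log n$, $1/n\le\kappa\le1/d$ and $W:=\lceil10\Lambda/\kappa\rceil$. Suppose the $z_\nu$ in \eqref{expsum} are $(\kappa,\Lambda)$-regular. If $|x_k|\ge e^{-\Lambda}$, then for either sign with $0\le k\pm W\le n$,
$$\sum_{j=1}^W|x_{k\pm j}|^2\gg\frac{|x_k|^2}{d\kappa}.$$
\end{lemma}

\begin{proposition}[Distance to the integers]\label{lattice}
Let $(x_k)$ be a real sequence of the form \eqref{expsum}, with $\Lambda=L^2$, $d\le L^4$ and the $z_\nu$ in an admissible set. Then
$$\sum_k\|x_k\|^2\ge\min\Big(\sum_kx_k^2,\ L^6\Big).$$
\end{proposition}

For random signs there is a second comparison. It is less precise than Theorem \ref{llt} but has a much longer range. We prove it in Section \ref{sec:sharp}.

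\begin{proposition}[Comparison for random signs]\label{signs}
Let $v_0,\dots,v_n\in\R^D$ and $\delta>0$, and let $X=\sum\xi_kv_k$ with independent uniform signs $\xi_k$. Put
$$\Sigma_k:=\delta^2\mathrm{Id}+\sum_{j<k}v_jv_j^T,\quad\Sigma:=\Sigma_{n+1},\quad\ell_k:=\langle v_k,\Sigma_k^{-1}v_k\rangle,\quad\ell:=\max_k\ell_k,$$
$$I:=\tfrac12\log\det(\Sigma/\delta^2),\qquad q(y):=\E\exp(-|X-y|^2/2\delta^2).$$
\begin{itemize}
\item[(i)] If $\ell\le1/2$, then $q(y)\le\exp\big(-(I+\frac12\langle y,\Sigma^{-1}y\rangle)/(1+2\ell)\big)$ for all $y$.
\item[(ii)] If $\ell\log^3n\le1$ and $\langle y,\Sigma^{-1}y\rangle\le1$, then
$$q(y)\ge\tfrac14\exp\Big(-\big(1+O(\ell^{1/2}\log^{3/2}n)\big)I\Big).$$
\end{itemize}
\end{proposition}

The density of $X+\delta Z$ is $(2\pi\delta^2)^{-D/2}q(y)$. With gaussian coefficients $q(y)$ would be exactly $\exp(-I-\frac12\langle y,\Sigma^{-1}y\rangle)$.

\section{Universality of rare events for the classical ensembles}

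\subsection{Flat, elliptic and Kac polynomials}

A \emph{window} is a disk of the following kind.
\begin{itemize}
\item Flat polynomials: $B(z_0,1)$ with $n^\eps\le|z_0|\le\sqrt n+1/\eps$.
\item Elliptic polynomials: $B(z_0,1)$ with $n^\eps\le|z_0|\le\sqrt n/\eps$.
\item Kac polynomials: $B(z_0,\frac1{10}(\frac1n+||z_0|-1|))$ with $||z_0|-1|\le n^{-\eps}$, and with $|z_0-\omega|\ge n^{-1+\eps}$ for all roots of unity $\omega$ of order at most $n^\eps$.
\end{itemize}
Windows turn out to be cells, and test sets are defined as before.

\begin{theorem}[Universality with relative error]\label{main}
Let $f$ be a flat, elliptic or Kac polynomial. Take at most $n^c$ windows, and at most $e^{n^c}$ test sets in their union. There is an event $\cE$ obeying \eqref{Ebound} such that, uniformly in the windows, the test sets and the set $A$,
$$\P(\cE,\ \bN(f)\in A)=(1+O(n^{-c}))\,\P(\bN(\tilde f)\in A)+O(e^{-n^c}).$$
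In particular, if $\E\exp(|\xi|^\eps)<\infty$, then
\begin{equation}\label{rel}
\P(\bN(f)\in A)=(1+O(n^{-c}))\,\P(\bN(\tilde f)\in A)+O(e^{-n^{c\eps/2}}).
\end{equation}
\end{theorem}

With this many test sets, $\bN(f)$ can record every zero in the windows to within $e^{-n^c/3}$, and whether it is real. Under the moment hypothesis of \cite{TV} alone, the theorem gives $\P(\bN(f)\in A)\ge(1-O(n^{-c}))\P(\bN(\tilde f)\in A)-O(e^{-n^c})$, and it bounds the total variation distance between $\bN(f)$ and $\bN(\tilde f)$ by $O(n^{-c})$.

\begin{remark}
Each type of restriction is needed, although the exponents are not optimal. For random signs, a nonempty event has probability at least $2^{-n-1}$. The Kac polynomial of odd degree with random signs vanishes at $1$ with probability comparable to $n^{-1/2}$. If $\xi$ has a power tail, a single coefficient of size $n^{O(1)}e^{O(r^2)}$ creates a hole of radius $r$ in the flat model, which for large $r$ is far more likely than \eqref{hole} allows.
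\end{remark}

\begin{remark}[Extreme statistics]
Assume $\E\exp(|\xi|^\eps)<\infty$. Consider $n^{O(1)}$ events, each determined by counts of zeroes in boundedly many windows, and count how many of them occur. Summing \eqref{rel} over tuples shows that each fixed factorial moment of this count is $1+O(n^{-c})$ times the gaussian one, plus $o(1)$. So gaussian limit laws for extreme gaps, holes and clusters that are proved by the method of moments transfer to $f$.
\end{remark}

\subsection{Holes and charge fluctuations}

\begin{theorem}[Comparison with the gaussian entire function]\label{gef}
Let $f$ be flat. Let $w_1,\dots,w_l$, with $l\le n^{c/20}$, be points at mutual distance at least $n^\eps$ in
$$U:=\{w:\ |w|\le\sqrt n-n^\eps,\ \Im w\ge n^\eps\}.$$
Take at most $\exp(n^{c/4})$ test disks, each contained in some $B(w_j,n^{c/20})$. Then Theorem \ref{main} holds with $c/4$ in place of $c$, and with the zeroes of $\tilde f$ near $w_j$ replaced by those of $G_j(z-w_j)$, where the $G_j$ are independent copies of $G$.
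\end{theorem}

\begin{corollary}\label{cor}
Let $f$ be flat, with $\E\exp(|\xi|^\eps)<\infty$.
\begin{itemize}
\item[(i)] Let $w\in U$ and $r\to\infty$ with $r\le n^{c'}$, where $c'>0$ depends only on $\eps$ (and on $\alpha$). Then \eqref{hole}, \eqref{jlm} and \eqref{forb} hold for $f(w+\cdot)$ in place of $G$. Each of the probabilities in \eqref{hole} and \eqref{jlm} is $1+o(1)$ times its value for $G$.
\item[(ii)] The largest zero-free disk of $f$ centred in $U$ has radius $(1+o(1))(4e^{-2}\log n)^{1/4}$ with probability $1-o(1)$.
\end{itemize}
\end{corollary}

\subsection{The threshold of universality}

\begin{theorem}[Hole probability for random signs]\label{sharp}
Let $f$ be flat, with $\xi$ uniform on $\{-1,1\}$. Let $|w|\le(1-\eps)\sqrt n$ and $\Im w\ge\eps\sqrt n$, and put $p(r):=\P(N_{B(w,r)}(f)=0)$.
\begin{itemize}
\item[(i)] If $r\to\infty$ and $r=o(n^{1/6}/\log n)$, then $-\log p(r)=(e^2/4+o(1))r^4$.
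\item[(ii)] There is $\sigma>0$ such that $-\log p(r)\asymp r\sqrt n$ for $n^{1/6}\le r\le\sigma\sqrt n$.
\end{itemize}
\end{theorem}

Thus the gaussian law fails as soon as $r/n^{1/6}\to\infty$. The exponent reflects a balance of entropy. About $r\sqrt n$ coefficients influence $f$ on $B(w,r)$, while a gaussian hole prescribes about $r^2$ numbers to $r^2$ digits each. We do not determine the behaviour inside the logarithmic gap between (i) and (ii).

\section{Proof of the replacement principle}\label{sec:replace}

\begin{lemma}[Sampling]\label{sample}
Let $H$ be holomorphic and bounded by $K$ on $B(0,4)$. If $|H|\le t$ at $M$ equally spaced points of the circle $|z|=2$, then $|H|\ll t+K2^{-M}$ on $B(0,3/2)$.
\end{lemma}

\begin{proof}
The Taylor coefficients obey $|H_j|\le K4^{-j}$. A discrete Fourier transform of the samples gives $|H_j|2^j\le t+2K2^{-M}$ for $j<M$. Use the second bound for $j<M$ and the first for $j\ge M$, and sum the series.
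\end{proof}

Put $t:=\delta^{1/2}$. Call a realization of $\tilde f$ \emph{stable} if, for every cell $B$,
\begin{itemize}
\item $|\tilde f_B|\le n^3$ on $4B$;
\item $|\tilde f_B|>t$ at each point of $B$ that lies on the boundary of a test disk or is an endpoint of a test interval;
\item in the real case, $|\tilde f_B|+|\tilde f_B'|>t$ on $B\cap\R$.
\end{itemize}

\begin{lemma}\label{stable}
The polynomial $\tilde f$ is stable with probability $1-O(e^{-L})$.
\end{lemma}

\begin{proof}
With probability $1-O(e^{-n})$ all the gaussian coefficients are at most $n$ in size. Then \eqref{norm} and \eqref{fB} give the first property, and the first two derivatives of $\tilde f_B$ are $n^{O(1)}$ on $B$.

By regularity, $a_k(z_0)\gg n^{-1/2}$ for $k=k_0$ and for an adjacent index. Condition on all coefficients except these two. In \eqref{fB} the two are multiplied by $a_{k_0}(z_0)$ and by $a_{k_0\pm1}(z_0)(z/|z_0|)^{\pm1}$. Hence, for $z\in B$ and $s\le1$,
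\begin{equation}\label{sb}
\P(|\tilde f_B(z)|\le s)\le n^{O(1)}\min(s,\ s^2/|\Im z|).
\end{equation}
In the real case, for real $x\in B$, we likewise have $\P(|\tilde f_B(x)|+|\tilde f_B'(x)|\le s)\le n^{O(1)}s^2$.

Take a test circle. Its part in $B$ with $|\Im z|\ge t^{2/3}$ has a $t$-net of $n^{O(1)}t^{-1}$ points. The rest consists of at most two arcs of total length $n^{O(1)}t^{1/3}$, and so has a $t$-net of $n^{O(1)}t^{-2/3}$ points. Apply \eqref{sb} on these nets with $s=n^{O(1)}t$. The second property then fails on this circle and this cell with probability at most $n^{O(1)}t^{1/3}$. In the same way, each endpoint and each segment $B\cap\R$ contributes at most $n^{O(1)}t$. Finally, $Le^Ln^{O(1)}t^{1/3}\le e^{-L}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{replace}]
Suppose that $\cE$ holds, that $f_0$ is a stable realization of $\tilde f$, and that $X(h)$ and $X(f_0)$ differ by at most $2L^2\delta$ in each real coordinate. By Lemma \ref{sample}, $|h_B-(f_0)_B|\le\delta^{2/3}$ on $\frac32B$ for every cell. By Cauchy's estimate, the derivatives differ by at most $n^{O(1)}\delta^{2/3}$ on $B$. So no function on the segment from $f_0$ to $h$ vanishes on a test circle or at an endpoint of a test interval, and none has a multiple zero in a test interval. It follows that $\bN(h)=\bN(f_0)$.

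Let $S(A)$ be the open set of points that are within $L^2\delta$, in each real coordinate, of $X(f_0)$ for some stable $f_0$ with $\bN(f_0)\in A$. Write $Y=X(h)+\delta Z$ and $\tilde Y=X(\tilde f)+\delta Z$. Outside an event of probability $O(e^{-L})$, all coordinates of $Z$ are smaller than $L^2$ in size. By Lemma \ref{stable},
$$\P(\tilde Y\in S(A))\ge\P(\bN(\tilde f)\in A)-O(e^{-L}).$$
By the first paragraph,
$$\P(\cE,\,Y\in S(A))-O(e^{-L})\le\P(\cE,\,\bN(h)\in A)\le\P(\cE,\,Y\notin S(A^c))+O(e^{-L}).$$
Apply hypothesis (ii) to both sides, and use the previous display for $A$ and for $A^c$.
\end{proof}

\section{Assumption verification: exponential sums}\label{sec:exp}

\subsection{Proof of Lemma \ref{slow}}

We treat the plus sign; the other is symmetric. Note that $W\kappa\le11\Lambda$ and $W\le n\le e^\Lambda$. By regularity, a weight with $a_k(z_\nu)<e^{-50\Lambda}$ stays below $e^{-39\Lambda}$ on $[k,k+W]$. Deleting these terms from \eqref{expsum} changes the sequence there by at most $e^{-35\Lambda}$ in $\ell^2$, which is negligible. The remaining weights stay above $e^{-61\Lambda}$, so they change by a factor within $e^{\pm\kappa}$ at each step. At least one term remains; let $z_1$ be its point. For $0\le j\le W$,
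$$x_{k+j}=\frac{a_{k+j}(z_1)}{a_k(z_1)}\sum_\nu b_\nu\Big(\frac{z_\nu}{|z_1|}\Big)^j,\qquad\sum_\nu|b_\nu|\le e^{3\Lambda},\qquad\big|\log|z_\nu/z_1|\big|\le2\kappa .$$
Put $\alpha_\nu:=e^{-3\kappa}z_\nu/|z_1|$ and $T(j):=\sum b_\nu\alpha_\nu^j$. Then $e^{-5\kappa}\le|\alpha_\nu|\le e^{-\kappa}$ and $T(0)=x_k$. Moreover $|T(j)|\le|x_{k+j}|$ for $j\le W$, and $\sum_{j>W}|T(j)|^2\ll e^{-13\Lambda}$.

Expand the Blaschke product
$$\prod_\nu\frac{z-\alpha_\nu}{1-\bar\alpha_\nu z}=\sum_{j\ge0}B_jz^j .$$
We have $\sum|B_j|^2=1$ and $|B_0|\ge e^{-5d\kappa}$. The product vanishes at each $\alpha_\nu$, so $\sum B_jT(j)=0$. By Cauchy--Schwarz,
$$\sum_{j\ge1}|T(j)|^2\ge\frac{|B_0|^2}{1-|B_0|^2}|x_k|^2\gg\frac{|x_k|^2}{d\kappa}.$$
The terms with $j>W$ are negligible here, and the lemma follows.\qed

\subsection{Proof of Proposition \ref{lattice}}

Here $\kappa=n^{-\eps/2}$ and $W=\lceil10L^2n^{\eps/2}\rceil$. Call $k$ \emph{large} if $|x_k|>1/2$. If no index is large there is nothing to prove, so assume that one is.

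Suppose that some $W$ consecutive indices are not large. We may choose them next to a large index. Lemma \ref{slow} then gives $\sum\|x_k\|^2\gg n^{\eps/2}/L^4$, which is more than enough. Such a run always exists in case (a), because $a_k(z_\nu)\le e^{-89L^2}$ for $|k-k_*|\le W$.

So we may assume that we are in case (b), and that every $W$ consecutive indices include a large one. Assume also, for a contradiction, that $\sum\|x_k\|^2\le L^6$.

\emph{Step 1: a long run of near-integers.} At most $L^{22}$ indices have $\|x_k\|>L^{-8}$. Put $N:=\lfloor n/L^{23}\rfloor$. There is an interval $[k_1,k_1+N]\subset[n/3,2n/3]$ containing none of these indices. A point with $|\log|z_\nu||\ge L^3/n$ has weights at most $e^{-L^3/3}$ on this interval, and we delete its term. Thus, for $0\le j\le N$,
$$x_{k_1+j}=t_j+O(e^{-L^3/4}),\qquad t_j=\sum_\nu b_\nu z_\nu^j,\qquad\sum_\nu|b_\nu|\le e^{3L^2},$$
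where now $1/2\le|z_\nu|^j\le2$. Let $y_j$ be the integer nearest to $x_{k_1+j}$, and put $e_j:=t_j-y_j$. Then
$$|y_j|\le e^{4L^2},\qquad|e_j|\le2L^{-8},\qquad\sum_j|e_j|^2\ll L^6 .$$

\emph{Step 2: an exact recurrence.} Let $J:=\lfloor L^7\rfloor$, and let $\mathsf S$ be the shift $(\mathsf Sy)_j=y_{j+1}$. There are $2^{J+1}$ polynomials of degree at most $J$ with coefficients $0$ and $1$. Their vectors of values at the $z_\nu$ fall into at most $e^{10L^6}$ boxes of side $e^{-4L^2}$. Subtract two polynomials in the same box, and divide by a power of $z$. This gives a polynomial $R$ of degree at most $J$, with coefficients in $\{0,\pm1\}$, such that $R(0)\ne0$ and $R(z_\nu)\ll e^{-4L^2}$ for all $\nu$.

The integers $R(\mathsf S)y=R(\mathsf S)t-R(\mathsf S)e$ are $O(1/L)$, so they vanish wherever they are defined. Hence $y$ extends to a two-sided integer sequence annihilated by $R(\mathsf S)$. Let $\Pi$ be its monic minimal polynomial, which is the same over $\C$ as over $\mathbb Q$. Since $\Pi$ divides $R$, it has integer coefficients, and its roots are nonzero and of modulus less than $2$.

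\emph{Step 3: the roots of $\Pi$ are roots of unity.} Let $\alpha$ be a root. Apply $\Pi(z)/(z-\alpha)$, evaluated at $\mathsf S$, to $y$. The result is a sequence $v_0\alpha^j$, and $v_0\ne0$ by minimality. The number $v_0$ lies in $\mathbb Z[\alpha]$. All its conjugates, and also $v_0\alpha^{N-J}$, have modulus at most $3^Je^{4L^2}\le e^{2J}$. Taking the norm gives $|v_0|\ge e^{-2J^2}$, and therefore $|\alpha|\le\exp(5J^2/N)$.

Blanksby and Montgomery \cite{BM} proved that a nonzero algebraic integer of degree at most $J$, all of whose conjugates have modulus at most $1+(30J^2\log6J)^{-1}$, is a root of unity. Since $N\ge J^5$, we conclude that $\Pi=\prod_l(z-\omega_l)$, where the $\omega_l$ are roots of unity of order at most $2J^2\le n^\eps$.

\emph{Step 4: separating $t$ from $y$.} Let $M:=\lceil80n^{1-\eps}\rceil$ and $h:=\lceil2L^2\rceil$, and put
$$Q(z):=\frac1M\sum_{j=0}^{M-1}z^j,\qquad\Psi(z):=\prod_l\Big(1-\big(Q(z/\omega_l)Q(\omega_l/z)\big)^h\Big).$$
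The Laurent polynomial $\Psi$ is divisible by $\Pi$, is bounded by $1$ on the unit circle, and has exponents in $[-N/4,N/4]$. By (b), $|Q((z_\nu/\omega_l)^{\pm1})|\le24n^{1-\eps}/M<1/e$. Hence $\Psi(z_\nu)=1+O(Je^{-4L^2})$. Since $\Psi(\mathsf S)y=0$, we obtain
$$t_j=(\Psi(\mathsf S)e)_j+O(Je^{-L^2})\qquad(N/4\le j\le3N/4).$$
By Plancherel's theorem, the sum of $|t_j|^2$ over this range is $O(L^6)$. But the range contains $\gg N/W$ large indices, and $N/W\gg n^{1-\eps/2}/L^{25}$. This is the desired contradiction.\qed

\section{Assumption verification: the local limit theorem}\label{sec:llt}

We prove Theorem \ref{llt}. Put $D:=2d$, $T:=L^2$ and $Y:=X+\delta Z$. Let $\Sigma$ be the covariance matrix of $Y$, which is also that of $\tilde X+\delta Z$, and write $|\eta|_\Sigma^2:=\langle\eta,\Sigma\eta\rangle$. For $\eta\in\R^D$ write
$$\langle\eta,X\rangle=\sum_k\Re(x_k(\eta)\xi_k),$$
with $x_k(\eta)$ real in the real case. Then
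\begin{equation}\label{var}
|\eta|_\Sigma^2\asymp\sum_k|x_k(\eta)|^2+\delta^2|\eta|^2 .
\end{equation}
If $|\eta|\le\delta^{-2}$ and $u$ is a bounded complex number, the sequences $x_k(\eta)$ and $\Re(ux_k(\eta))$ have the form \eqref{expsum}, with $\Lambda=L^2$ and at most $L^4$ terms.

\emph{Step 1: truncation.} Let $\theta_k:=\sup\{|x_k(\eta)|:|\eta|_\Sigma=1\}$. Since $|\eta|_\Sigma=1$ forces $|\eta|\le1/\delta$, Lemma \ref{slow} gives $\theta_k\le n^{-\eps/6}$. Expanding in a basis orthonormal for $|\cdot|_\Sigma$ gives $\sum\theta_k^2\ll D$. Put
$$H_k:=\min\big(n,\,(2T\theta_k)^{-1}\big),\qquad\cE:=\{|\xi_k|\le H_k\text{ for all }k\}.$$
Then $H_k\ge L$, and
\begin{equation}\label{Hsum}
\sum_kH_k^{-2-\eps}\ll n^{-1}+T^3Dn^{-\eps^2/6}\ll1/L .
\end{equation}
These two facts imply \eqref{Ebound}.

Let $p$ be the density of the measure $\P(\cE,Y\in\cdot)$, and let $M(\zeta):=\E1_\cE e^{\langle\zeta,Y\rangle}$, with the pairing extended bilinearly to complex $\zeta$. Fix $y=\Sigma u$ with $|u|_\Sigma\le T$. By Fourier inversion,
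\begin{equation}\label{inv}
p(y)=(2\pi)^{-D}\int_{\R^D}M(u+i\eta)e^{-\langle u+i\eta,y\rangle}\,d\eta .
\end{equation}

\emph{Step 2: low frequencies.} Let $|\eta|_\Sigma\le T$. The variable $w_k:=\Re(x_k(u)\xi_k)+i\Re(x_k(\eta)\xi_k)$ has mean zero and obeys $|w_k|\le|\xi_k|/H_k$. Treating the cases $|\xi_k|\le H_k$ and $|\xi_k|>H_k$ separately, we find
$$\E1_{|\xi_k|\le H_k}e^{w_k}=1+\tfrac12\E w_k^2+O(H_k^{-2-\eps})=\exp\big(\tfrac12\E w_k^2+O(H_k^{-2-\eps})\big).$$
By \eqref{Hsum}, the integrand in \eqref{inv} therefore equals
\begin{equation}\label{low}
(1+O(1/L))\exp\big(-\tfrac12|u|_\Sigma^2-\tfrac12|\eta|_\Sigma^2\big).
\end{equation}
Since $T^2=L^4$ and $D\le6L^3$, these frequencies contribute $(1+O(1/L))\tilde p(y)$, where $\tilde p$ is the centred gaussian density with covariance $\Sigma$.

\emph{Step 3: high frequencies.} Let $\xi'$ be an independent copy of $\xi$. Let $E$ be the event $|\xi|,|\xi'|\le H$, where the constant $H$ is so large that $\E1_E(\Re(x(\xi-\xi')))^2\gg|x|^2$ for all $x$ (all real $x$, in the real case). Put $s_k:=\Re(x_k(\eta)(\xi-\xi'))/2\pi$.

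Truncate the law of $\xi_k$ at $H_k$, tilt it by $e^{\Re(x_k(u)\xi_k)}$, and normalize it. The resulting law dominates $e^{-1}$ times the original one on $\{|\xi|\le H\}$. The squared modulus of its characteristic function at $x_k(\eta)$ is therefore at most $1-e^{-2}\E1_E(1-\cos2\pi s_k)$. Hence
$$\frac{|M(u+i\eta)|}{M(u)}\le\exp\Big(-\sigma\,\E1_E\sum_k\|s_k\|^2-\tfrac12\delta^2|\eta|^2\Big).$$
On $E$ we have $\sum s_k^2\ll\sum|x_k(\eta)|^2$, while $\E1_E\sum s_k^2\gg\sum|x_k(\eta)|^2$. So for $|\eta|\le\delta^{-2}$, Proposition \ref{lattice} gives
$$\E1_E\sum_k\|s_k\|^2\gg\min\Big(\sum_k|x_k(\eta)|^2,\ L^6\Big).$$
For larger $\eta$ we have $\delta^2|\eta|^2\ge L^6$. Now use \eqref{var}, and \eqref{low} at $\eta=0$. For every $\eta$, the integrand in \eqref{inv} is
$$\ll e^{-|u|_\Sigma^2/2}\Big(e^{-\sigma|\eta|_\Sigma^2}+e^{-\sigma L^6}e^{-\delta^2|\eta|^2/4}\Big).$$
Since $\det\Sigma\le n^{O(D)}$, the contribution of $|\eta|_\Sigma>T$ is at most $\tilde p(y)$ times
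$$e^{-\sigma L^4/2+O(D)}+e^{-\sigma L^6+O(L^5)}\ll1/L .$$

\emph{Step 4: conclusion.} We have shown that $p=(1+O(1/L))\tilde p$ on the ellipsoid $\langle y,\Sigma^{-1}y\rangle\le T^2$. Take a $\frac12$-net of the sphere $|v|_\Sigma=1$ with at most $5^D$ points. A point $y$ outside the ellipsoid has $\langle v,y\rangle>T/2$ for some $v$ in the net. By \eqref{low}, $M(Tv/2)\ll e^{T^2/8}$. Markov's inequality now shows that $p$ has mass $O(5^De^{-T^2/8})=O(e^{-L})$ outside the ellipsoid, and the same holds for $\tilde p$.\qed

\section{Universality for the classical ensembles}

We first describe the flat and elliptic weights. Let $R=|z|$ be large, with $R\le\sqrt n+O(1)$ in the flat case and $R\ll\sqrt n$ in the elliptic case. Put $\mu=R^2$ and $\mu=nR^2/(n+R^2)$ respectively. The ratio $a_{k+1}(z)^2/a_k(z)^2$ equals $R^2/(k+1)$, respectively $(n-k)R^2/((k+1)n)$. Its logarithm decreases in $k$, is $O(R^{-2})$ at $k=\mu$, and has derivative comparable to $-R^{-2}$ when $|k-\mu|\le\sigma R^2$. The largest weight is at most $1$ and occurs at an index $k_0=\mu+O(R)$. Summing the logarithms from $k_0$ gives
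\begin{equation}\label{weights}
a_k(z)\ll\exp\big(-\sigma\min((k-\mu)^2/R^2,\ |k-\mu|)\big).
\end{equation}
Consequently
\begin{equation}\label{reg}
z\text{ is }(O(\sqrt\Lambda/R),\Lambda)\text{-regular for }1\le\Lambda\le\sigma R^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Let $B$ be a flat or elliptic window. By \eqref{reg}, the points of $5B$ are regular. By \eqref{weights}, they satisfy (a) with $k_*=0$. On $5B$ we have $|z/z_0|^{k-k_0}\le e^{O(|k-k_0|/|z_0|)}$, so each term of \eqref{norm} is $O(1)$.

Let $B$ be a Kac window. Here $a_{k+1}(z)/a_k(z)=|z|$, so the points of $5B$ are regular, and (b) follows from the triangle inequality. If $|z_0|\le1$, take $k_0=0$. Then $a_k(z_0)\le|z_0|^k$, and $|z|\le1+1/2n$ on $5B$, which gives \eqref{norm}. If $|z_0|>1$, take $k_0=n$ and argue symmetrically.

So windows are cells, and the union of the disks $5B$ is admissible. By \eqref{norm}, each entry of $X(f)$ has the form $\lambda f(z)/\sqrt{V(z)}$ with $|\lambda|\le n^2$. Theorem \ref{llt} gives an event $\cE$ that satisfies hypothesis (ii) of Theorem \ref{replace}. On $\cE$ we have $|f_B|\le n^3$, which is hypothesis (i). This proves the first claim, and \eqref{rel} follows from \eqref{Ebound}.
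\end{proof}

\begin{proof}[Proof of Theorem \ref{gef}]
Work with $\eps/2$ in place of $\eps$, so that $L=n^{c/4}$. Cover the disks $B(w_j,n^{c/20})$ by at most $L$ windows. By Theorem \ref{main}, it suffices to apply Theorem \ref{replace} to the function that is given near $w_j$ by
$$h(z):=G_j(z-w_j)\exp\big(\bar w_j(z-w_j)+|w_j|^2/2\big).$$
We have $\E h(z)h(z')=0$. Also $\E h(z)\overline{h(z')}$ equals $e^{z\bar z'}$ if $z,z'$ are near the same $w_j$, and equals $0$ otherwise. For $\tilde f$, the corresponding moments are partial sums of $e^{zz'}$ (or $0$, in the complex case) and of $e^{z\bar z'}$.

Divide all these by $e^{(|z|^2+|z'|^2)/2}$. The two exponentials then have moduli $e^{-|z-\bar z'|^2/2}$ and $e^{-|z-z'|^2/2}$, and the tails $k>n$ of their series are $O(e^{-\sigma n^{2\eps}})$. Since $V(z)\asymp e^{|z|^2}$, the covariance matrices $\Sigma$ and $\Sigma'$ of $X(\tilde f)+\delta Z$ and $X(h)+\delta Z$ differ by at most $\delta^3$ in each entry. Both dominate $\delta^2\mathrm{Id}$, so with $D=2d$,
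\begin{equation}\label{close}
(1-D\delta)\Sigma\preceq\Sigma'\preceq(1+D\delta)\Sigma .
\end{equation}
The two gaussian densities therefore have ratio $1+O(1/L)$ on the ellipsoid $\langle y,\Sigma^{-1}y\rangle\le L^4$, and both have mass $O(e^{-L})$ outside it.

Finally, $\E|h_B|^2\ll n^4$ on $5B$. By subharmonicity and Markov's inequality, hypothesis (i) holds on an event of probability $1-O(e^{-L})$. Take this event as $\cE$; hypothesis (ii) then follows from the previous paragraph.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The events in \eqref{hole}--\eqref{forb} are determined by counts in at most three disks. The events in \eqref{hole} and \eqref{jlm} have probability at least $\exp(-r^{O_\alpha(1)})$ for $G$. This dominates the additive error in Theorem \ref{gef} when $c'$ is small, which proves (i).

For (ii), fix a small $\tau>0$. If $r^4=(1+\tau)4e^{-2}\log n$, then by (i) and a union bound, with probability $1-o(1)$ there is no hole of radius $r-1$ centred at any point of a $1$-net of $U$. So there is no hole of radius $r$ centred in $U$.

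Now let $r^4=(1-\tau)4e^{-2}\log n$, so that $G$ has hole probability $p_0=n^{-1+\tau+o(1)}$. Put $\eps'=\min(\eps,\tau/4)$, and choose $\gg n^{1-2\eps'}$ points of $U$ at mutual distance at least $n^{\eps'}$. Apply Theorem \ref{gef} with $\eps'$ in place of $\eps$. A hole occurs at a given point with probability $(1+o(1))p_0$, and at two given points with probability $(1+o(1))p_0^2$. The expected number of holes tends to infinity, so Chebyshev's inequality finishes the proof.
\end{proof}

\section{The threshold for random signs}\label{sec:sharp}

\subsection{Proof of Proposition \ref{signs}}

We use the identity
\begin{equation}\label{SM}
A^{-1}-(A+vv^T)^{-1}=\frac{A^{-1}vv^TA^{-1}}{1+\langle v,A^{-1}v\rangle},
\end{equation}
and the formula $2I=\sum\log(1+\ell_k)$.

(i) Put $s:=1+2\ell$, $T_k:=\delta^2\mathrm{Id}+s\sum_{j<k}v_jv_j^T$ and $\ell_k':=\langle v_k,T_k^{-1}v_k\rangle\le\ell$. With $b:=\langle v_k,T_k^{-1}y\rangle$,
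\begin{align*}
\E\exp\big(-\tfrac12\langle y-\xi_kv_k,T_k^{-1}(y-\xi_kv_k)\rangle\big)&=\exp\big(-\tfrac12\langle y,T_k^{-1}y\rangle-\tfrac12\ell_k'\big)\cosh b\\
&\le\exp\big(-\tfrac12\langle y,T_{k+1}^{-1}y\rangle-\tfrac12\ell_k'\big).
\end{align*}
The inequality follows from $\cosh b\le e^{b^2/2}$, \eqref{SM} and $s\ge1+s\ell_k'$. By induction,
$$q(y)\le\exp\Big(-\tfrac12\langle y,T_{n+1}^{-1}y\rangle-\tfrac12\sum_k\ell_k'\Big).$$
Now $T_{n+1}\preceq s\Sigma$, and $s\sum\ell_k'\ge\sum\log(1+s\ell_k')=\log\det(T_{n+1}/\delta^2)\ge2I$. This proves (i).

(ii) We choose the signs in the order $k=n,n-1,\dots,0$, with a bias that steers their sum towards $y$. Put
$$\rho_k:=y-\sum_{j\ge k}\xi_jv_j,\qquad u_k:=\Sigma_k^{-1}\rho_k,\qquad b_k:=\langle v_k,u_{k+1}\rangle,\qquad E_k:=\langle\rho_k,u_k\rangle .$$
The number $b_k$ depends only on the signs $\xi_j$ with $j>k$. Since $\Sigma_{k+1}=\Sigma_k+v_kv_k^T$, we have
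\begin{align}
u_k&=u_{k+1}-(\xi_k-b_k)\Sigma_k^{-1}v_k,\label{urec}\\
E_k&=E_{k+1}-2\xi_kb_k+b_k^2+(\xi_k-b_k)^2\ell_k .\label{Erec}
\end{align}
Define a new law $\mathbf Q$ as follows. As long as $|b_j|\le4\sqrt{\ell_j\log n}$ for all $j\ge k$, give $\xi_k$ conditional mean $b_k$. After the first violation, use unbiased signs. Let $\mathcal G$ be the event that no violation occurs.

By \eqref{urec},
$$b_k=\langle v_k,\Sigma^{-1}y\rangle-\sum_{j>k}(\xi_j-b_j)\langle v_k,\Sigma_j^{-1}v_j\rangle .$$
The first term is at most $\sqrt{\ell_k}$ in size. The sum, stopped at the first violation, is a $\mathbf Q$-martingale. By \eqref{SM} and telescoping,
$$\sum_{j>k}\langle v_k,\Sigma_j^{-1}v_j\rangle^2\le2\langle v_k,\Sigma_{k+1}^{-1}v_k\rangle\le2\ell_k .$$
By the Azuma--Hoeffding inequality, the stopped sum exceeds $3\sqrt{\ell_k\log n}$ in size with probability at most $2n^{-9/4}$. Hence $\mathbf Q(\mathcal G)\ge1/2$.

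On $\mathcal G$ we have
$$\log\frac{d\mathbf Q}{d\P}=\sum_k\log(1+\xi_kb_k)=\sum_k\big(\xi_kb_k-\tfrac12b_k^2+O(|b_k|^3)\big).$$
Add half the sum of the identities \eqref{Erec}. The terms $\xi_kb_k$ and $b_k^2$ cancel, and we obtain
$$\tfrac12E_0+\log\frac{d\mathbf Q}{d\P}=\tfrac12E_{n+1}+\tfrac12\big(1+O(\ell^{1/2}\log^{3/2}n)\big)\sum_k\ell_k .$$
Here $E_0=|X-y|^2/\delta^2$, $E_{n+1}\le1$ and $\sum\ell_k=2(1+O(\ell))I$. Since $q(y)\ge\E_{\mathbf Q}[1_{\mathcal G}e^{-E_0/2}\,d\P/d\mathbf Q]$, claim (ii) follows.\qed

\subsection{Proof of Theorem \ref{sharp}(i)}

Both parts of the theorem use the following estimate. Let $r\le\sigma\sqrt n$, $\log n\le\Lambda\le\sigma n$ and $\delta=e^{-\Lambda}$. Let $X=(\lambda_jf(z_j)/\sqrt{V(z_j)})_{j\le d}$, with $z_j\in B(w,4r)$, $|\lambda_j|\le e^\Lambda$ and $d\le\sigma\sqrt{n/\Lambda}$. Then, in the notation of Proposition \ref{signs},
\begin{equation}\label{lev}
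\ell\ll d\sqrt{\Lambda/n}.
\end{equation}
Indeed, $\ell_k$ is the supremum of $x_k^2$ over the sequences $x_j=\langle\eta,v_j\rangle$ with $\sum_{j<k}x_j^2+\delta^2|\eta|^2=1$. These sequences have the form \eqref{expsum} with $2d$ terms. If $|x_k|\ge e^{-\Lambda}$, then $k\gg n$ by \eqref{weights}. So Lemma \ref{slow} applies with the minus sign and, by \eqref{reg}, with $\kappa\asymp\sqrt{\Lambda/n}$. This gives \eqref{lev}.

By Corollary \ref{cor} we may assume $r\ge n^{c'}$. Fix $0<\tau<1/10$, and put
$$F(\zeta):=f(w+\zeta)e^{-\bar w\zeta-|w|^2/2}.$$
Cauchy--Schwarz gives $|f(z)|\le\sqrt{n+1}\,e^{|z|^2/2}$. Hence $F$ is \emph{bounded}, by which we mean that $|F|\le e^{9r^2}$ on $B(0,4r)$. The function $G$ is bounded with probability $1-O(e^{-n})$. Errors of size $e^{-n}$ will be negligible, since $r^4\le n^{2/3}$.

Call a function \emph{tiny} if its modulus is at most $e^{-10r^2}$ on $B(0,r/2)$. If $G$ is tiny, Cauchy's estimate gives $|g_j|\le e^{-9r^2}$ for all $j\le r^2$. So $G$ is tiny with probability at most $e^{-18r^4}$, which is negligible compared with \eqref{hole} at radius $r/(1-\tau)$.

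Let $H$ be bounded, not tiny, and free of zeroes in $B(0,\rho)$, where $r\le\rho\le2r$. Harnack's inequality for $9r^2-\log|H|$ gives a constant $K=K(\tau)\ge10$ such that
\begin{equation}\label{harnack}
|H|\ge e^{-Kr^2}\quad\text{on }B(0,(1-\tau)\rho).
\end{equation}

Take $\Lambda:=10Kr^2$ and $\delta:=e^{-\Lambda}$. Let $X(H)$ be the vector of values of $H$ at $d=\lceil2\Lambda\rceil$ equally spaced points of the circle $|\zeta|=2r$. By Lemma \ref{sample}, two functions bounded by $ne^{9r^2}$ on $B(0,4r)$, whose sample vectors differ by $O(n^2\delta)$, differ by at most $e^{-2Kr^2}$ on $B(0,3r/2)$. We call such functions \emph{close}.

Put $Y:=X(F)+\delta Z$ and $\tilde Y:=X(G)+\delta Z$. As in the proof of Theorem \ref{gef}, their covariance matrices differ by $O(e^{-\sigma n})$ in each entry, so they obey \eqref{close}. Moreover $I\ll d\Lambda\ll_\tau r^4$ and $d\log n=o(r^4)$. By \eqref{lev},
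$$\ell\ll_\tau r^3/\sqrt n=o(\log^{-3}n).$$
Proposition \ref{signs}(i) now shows that the density of $Y$ is everywhere at most $e^{o(r^4)}$ times that of $2\tilde Y$. Proposition \ref{signs}(ii) shows that it is at least $e^{-o(r^4)}$ times that of $\tilde Y/n$ on the ellipsoid $\langle y,\Sigma^{-1}y\rangle\le1$. This ellipsoid contains $\tilde Y/n$ with probability at least $1-e^{-n}$. Thus, for all Borel sets $S$,
\begin{equation}\label{ldp}
e^{-o(r^4)}\big(\P(\tilde Y/n\in S)-e^{-n}\big)\le\P(Y\in S)\le e^{o(r^4)}\,\P(2\tilde Y\in S).
\end{equation}
In the rest of the proof we discard the events that $|Z|\ge n$ or that $G$ is not bounded.

For the upper bound, let $S$ be the $n\delta$-neighbourhood of the vectors $X(F)$ that arise from sign choices with no zero in $B(0,r)$. If $2\tilde Y\in S$, then $2G$ is close to such an $F$. By \eqref{harnack}, $G$ is then either tiny or free of zeroes in $B(0,(1-\tau)r)$. So \eqref{hole} and \eqref{ldp} give
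$$-\log p(r)\ge(e^2/4+o(1))(1-\tau)^4r^4 .$$

For the lower bound, let $S$ be the $\delta$-neighbourhood of the vectors $X(H)/n$, where $H$ is bounded, not tiny, and free of zeroes in $B(0,r/(1-\tau))$. If $G$ is such a function, then $\tilde Y/n\in S$. If $Y\in S$, then $nF$ is close to such a function, and by \eqref{harnack} it has no zero in $B(0,r)$. Hence
$$-\log p(r)\le(e^2/4+o(1))(1-\tau)^{-4}r^4 .$$
Letting $\tau\to0$ completes the proof.\qed

\subsection{Proof of Theorem \ref{sharp}(ii)}

\emph{Upper bound for $p(r)$.} Suppose $f$ has no zero in $B(w,r)$, and put
$$u(z):=\tfrac12\log(n+1)+\tfrac12|z|^2-\log|f(z)|\ge0 .$$
The function $u+\frac12(r^2-|z-w|^2)$ is positive and harmonic on $B(w,r)$, and is at least $r^2/2$ at $w$. So it is at least $r^2/2$ at some point of the circle $|z-w|=r/2$, where the added term equals $3r^2/8$. By Harnack's inequality, $u\ge r^2/16$ on one of $O(1)$ fixed disks of radius $\gg r$ in $B(w,r)$.

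Fix one of these disks, and let $d:=\lfloor\sigma_1\sqrt n/r\rfloor$ for a small constant $\sigma_1$. Then $d\ge1$ if $\sigma\le\sigma_1$. Also $d\le\sigma_1r^2$, so the disk contains points $z_1,\dots,z_d$ at mutual distance at least $4$. Take $X:=(f(z_j)e^{-|z_j|^2/2})_j$, $\Lambda:=r^2/20$ and $\delta:=e^{-\Lambda}$. By \eqref{lev}, $\ell\le1/2$.

Up to errors $O(e^{-\sigma n})$, we have $|\E X_j\overline{X_{j'}}|=e^{-|z_j-z_{j'}|^2/2}$ and $\E X_jX_{j'}=0$. Hence $\Sigma\succeq\frac14\mathrm{Id}$, and $e^{-I}\le(2\delta)^{2d}$. If $u\ge r^2/16$ on the disk, then $|X_j|\le\delta$ for all $j$. By Proposition \ref{signs}(i), this has probability at most
$$e^{d/2}q(0)\le(4\delta)^d .$$
Since $d\Lambda\gg r\sqrt n$, a union bound over the disks gives $-\log p(r)\gg r\sqrt n$.

\emph{Lower bound for $p(r)$.} Let $R:=|w|$ and $k_0:=\lfloor R^2\rfloor$. Let $[k_1,k_2]$ be the range of integers with $|k-R^2|\le ArR$, where $A$ is a large constant. If $\sigma$ is small in terms of $A$, then $R^2/2+1\le k_1$ and $k_2\le n$. With probability $2^{-O(Ar\sqrt n)}$ we have $\xi_{k_0}=-1$ and $\xi_k=1$ for all other $k\in[k_1,k_2]$. We show that this event forces a hole.

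Let $z=\rho e^{i\theta}\in B(w,r)$, so that $\eps/2\le\theta\le\pi$, and put
$$\phi(s):=e^{-\rho^2/2}\rho^s\,\Gamma(s+1)^{-1/2}.$$
By Stirling's formula, $\phi(k_0)\ge e^{-O(r^2)}$ with a constant independent of $A$. Also $\phi(x)\ll1$ for all $x\ge0$, and $\phi(x)\le e^{-\sigma_2A^2r^2}$ when $|x-R^2|\ge ArR-1$, for a constant $\sigma_2>0$. The product formula for $\Gamma$ gives $|\phi(x+iy)|\le\phi(x)e^{y^2/4x}$.

By the residue theorem,
$$\sum_{k=k_1}^{k_2}\phi(k)e^{ik\theta}=\oint\frac{\phi(s)e^{i\theta s}}{e^{2\pi is}-1}\,ds,$$
where the contour is the boundary of the rectangle $k_1-\frac12\le\Re s\le k_2+\frac12$, $|\Im s|\le\theta R^2$. On this contour the integrand is $O(\phi(\Re s)e^{-\theta|\Im s|/2})$. The sum is therefore $O(e^{-\sigma_2A^2r^2}+ne^{-\theta^2R^2/2})$. The indices outside $[k_1,k_2]$ contribute at most $ne^{-\sigma_2A^2r^2}$ to $f(z)e^{-\rho^2/2}$, whatever their signs. Thus
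$$|f(z)|e^{-\rho^2/2}\ge2\phi(k_0)-O\big(ne^{-\sigma_2A^2r^2}+ne^{-\theta^2R^2/2}\big).$$
This is positive if $A$ is large and then $\sigma$ is small. Hence $-\log p(r)\ll r\sqrt n$.\qed

\begin{thebibliography}{99}

\bibitem{AN} A. Aguirre and H. H. Nguyen, \emph{Central limit theorem for real zeros of random Weyl polynomials with general coefficients}, arXiv:2609.06754.

\bibitem{ANW} A. Aguirre, H. H. Nguyen and J. Wang, \emph{Real roots of random Weyl polynomials with general coefficients: expectation and variance}, arXiv:2511.07735.

\bibitem{ALS} R. Alweiss, Y. P. Liu and M. Sawhney, \emph{Discrepancy minimization via a self-balancing walk}, Proceedings of STOC 2021.

\bibitem{BM} P. E. Blanksby and H. L. Montgomery, \emph{Algebraic integers near the unit circle}, Acta Arith. 18 (1971).

\bibitem{BZ} R. Butez and O. Zeitouni, \emph{Universal large deviations for Kac polynomials}, Electron. Commun. Probab. 22 (2017).

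\bibitem{CN} N. A. Cook and H. H. Nguyen, \emph{Universality of the minimum modulus for random trigonometric polynomials}, Discrete Analysis (2021).

\bibitem{DNN} Y. Do, H. H. Nguyen and O. Nguyen, \emph{Random trigonometric polynomials: universality and non-universality of the variance for the number of real roots}, arXiv:1912.11901.

\bibitem{GN} S. Ghosh and A. Nishry, \emph{Gaussian complex zeros on the hole event: the emergence of a forbidden region}, Comm. Pure Appl. Math. 72 (2019).

\bibitem{KS} S. V. Konyagin and W. Schlag, \emph{Lower bounds for the absolute value of random polynomials on a neighborhood of the unit circle}, Trans. Amer. Math. Soc. 351 (1999).

\bibitem{MY} M. Michelen and O. Yakir, \emph{Limit law for root separation in random polynomials}, preprint (2025).

\bibitem{NSV} F. Nazarov, M. Sodin and A. Volberg, \emph{The Jancovici--Lebowitz--Manificat law for large fluctuations of random complex zeroes}, Comm. Math. Phys. 284 (2008).

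\bibitem{NV} O. Nguyen and V. Vu, \emph{Roots of random functions: a framework for local universality}, Amer. J. Math. 144 (2022).

\bibitem{Ni} A. Nishry, \emph{Asymptotics of the hole probability for zeros of random entire functions}, Int. Math. Res. Not. (2010).

\bibitem{ST} M. Sodin and B. Tsirelson, \emph{Random complex zeroes III. Decay of the hole probability}, Israel J. Math. 147 (2005).

\bibitem{TV} T. Tao and V. Vu, \emph{Local universality of zeroes of random polynomials}, Int. Math. Res. Not. (2015).

\end{thebibliography}
\end{document}
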